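\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{fullpage}
\numberwithin{equation}{section}

\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\wt{wt}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Spf{Spf}
\DeclareMathOperator\coker{coker}
\DeclareMathOperator\Def{Def}
\DeclareMathOperator\CC{CC}
\DeclareMathOperator\tr{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Rcal}{\mathcal{R}}
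\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\Xfrak}{\mathfrak{X}}
\newcommand{\lieb}{\mathfrak{b}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\lieh}{\mathfrak{h}}
\newcommand{\lieq}{\mathfrak{q}}
\newcommand{\liet}{\mathfrak{t}}
\newcommand{\lieu}{\mathfrak{u}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sat}{\mathrm{sat}}
\newcommand{\eps}{\varepsilon}
\newcommand{\iHom}{\underline{\mathrm{Hom}}}
\newcommand{\iEnd}{\underline{\mathrm{End}}}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defn}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{theo0}{Theorem}[section]

\title[Weight fibres of the trianguline variety]{Weight fibres of the trianguline variety and the locally analytic Breuil--M\'ezard conjecture}
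\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the cycle of every fibre of the trianguline variety over weight space, with no hypothesis on the Galois representations or on the weights. The fibres are equidimensional, and their multiplicities are those of the characteristic cycles of Verma modules. We deduce the locally analytic Breuil--M\'ezard conjecture of Breuil, Hellmann and Schraen. The main tool is a smoothness theorem, valid for every trianguline $(\varphi,\Gamma)$-module, for the deformations of a filtration by maximal de Rham subquotients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a finite extension $K$ of $\Qp$ of degree $d$, a large finite extension $L$ of $\Qp$, and a continuous representation $\overline r$ of the absolute Galois group $\Gcal_K$, of dimension $n$ over the residue field of $L$. Let $\Xfrak$ be the rigid space of framed deformations of $\overline r$. Let $\Tcal$ and $\Wcal$ be the rigid spaces of characters of $K^\times$ and $\Ocal_K^\times$. The \emph{trianguline variety} $X\subset\Xfrak\times\Tcal^n$ is the Zariski closure of the set of pairs $(r,\delta)$ such that $r$ is trianguline of regular parameter $\delta$. It is the local counterpart of an eigenvariety.

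Breuil, Hellmann and Schraen \cite{BHS} found that near certain points $X$ has the singularities of a variety from Springer theory. In particular the fibre $X_\delta$ of $X$ over $\delta\in\Tcal^n$ can be non-reduced. They conjectured that its cycle is governed by the Jordan--H\"older constituents of the locally $\Qp$-analytic principal series
$$I_\delta:=\big(\mathrm{Ind}_{\overline B(K)}^{\GL_n(K)}\delta_1\otimes\delta_2\eps\otimes\cdots\otimes\delta_n\eps^{n-1}\big)^{\mathrm{an}},$$
where $\overline B$ is the lower triangular Borel subgroup and $\eps$ is the cyclotomic character. This is an analogue in characteristic $0$ of the geometric Breuil--M\'ezard conjecture, in which these constituents replace Serre weights. We prove their conjecture, and we prove a version of it which holds at every Galois representation.

Write $\chi\sim\chi'$ if two characters of $K^\times$ differ by an algebraic character. A point $\delta\in\Tcal^n$ is \emph{generic} if $\delta_i\not\sim\delta_j$ and $\delta_i\not\sim\eps\delta_j$ for $i\neq j$. A trianguline representation is generic if its parameters are. Let $m_{\delta,\Pi}$ be the multiplicity in $I_\delta$ of an irreducible representation $\Pi$, and set
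$$e:=n^2+d\,\frac{n(n-1)}2=\dim X-\dim\Wcal^n.$$

\begin{theo0}[Theorem \ref{BM}]\label{intro1}
Let $r\in\Xfrak(L)$ be trianguline and generic. There is a unique family of effective cycles $C_{r,\Pi}$ of dimension $e-n$ on $\Spec\widehat\Ocal_{\Xfrak,r}$, indexed by the irreducible constituents $\Pi$ of the principal series, such that for all $\delta\in\Tcal^n(L)$:
$$[\Spec\widehat\Ocal_{X_\delta,(r,\delta)}]=\sum_\Pi m_{\delta,\Pi}\,C_{r,\Pi}.$$
\end{theo0}

This is \cite[Conj.~4.3.4]{BHS}; see Remark \ref{wording} for two points of wording. The Sen weights of $r$ need not be integral or distinct.

Genericity cannot be dropped from this statement. Already for $n=2$, the fibre $X_\delta$ can have dimension $e-1$ at a semistable point. The fibres which behave well everywhere are the fibres $X_\eta$ over the points $\eta\in\Wcal^n$. Passing from $\delta$ to its restriction $\eta$ amounts to restricting $I_\delta$ to $\GL_n(\Ocal_K)$, as one does in the original Breuil--M\'ezard conjecture.

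A fibre $X_\eta$ can have irreducible components on which no $r$ is generic. The next theorem says that the only degeneracies which persist along a component are of Steinberg type. Let $D(r)$ be the $(\varphi,\Gamma_K)$-module of $r$ over the Robba ring $\Rcal$, and let $E(\chi):=\Rcal(\chi)[1/t]$. Call a $(\varphi,\Gamma_K)$-module over $\Rcal[1/t]$ \emph{special} if it is a twist of a semistable module whose monodromy operator is regular nilpotent. Every $E(\chi)$ is special. Call $r$ \emph{good} if the Jordan--H\"older factors of $D(r)[1/t]$ are pairwise non-isomorphic, and if $D(r)[1/t]$ has a filtration with special graded pieces such that any two factors $E(\chi)$, $E(\eps\chi)$ lie in the same piece.

\begin{theo0}[Corollary \ref{equidim}]\label{intro2}
For every $\eta\in\Wcal^n(L)$, each irreducible component of $X_\eta$ has dimension $e$, and the points $(r,\delta)$ with $r$ good are Zariski dense in it.
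\end{theo0}

We turn to multiplicities. Let $\mu$ be the weight of $\eta$ and $O(\mu)$ its orbit under its integral Weyl group. For $\lambda\in O(\mu)$, let $\eta_\lambda$ be the twist of $\eta$ by an algebraic character which has weight $\lambda$. The same twist lets us view all the $X_{\eta_\lambda}$ inside one space. Let $Z_\eta$ be the Zariski closure of the set of $(r,\delta)$ such that $\delta$ extends $\eta$, and $r$ is good and trianguline of parameter $\delta$. In \S\ref{cycles} we define two matrices of non-negative integers. The first, $m(\mu,\lambda)$, gives the multiplicities of simple modules in Verma modules. The second, $a(\mu,\lambda)$, gives the characteristic cycles of simple modules. Set
$$C_\eta:=\sum_{\lambda\in O(\mu)}a(\mu,\lambda)\,[Z_{\eta_\lambda}].$$
Finally, suppose that $\delta$ has weight $\mu$ and that $k:=\mu_i-\mu_{i+1}$ is a positive integer at every embedding of $K$. Then we set
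\begin{equation}\label{star}
s_i*\delta:=(\delta_1,\dots,\delta_{i+1}z^{k},\delta_iz^{-k},\dots,\delta_n),
\end{equation}
and we define $s_i*\eta$ in the same way. These moves preserve the weight and generate an equivalence relation $\approx$. They account for the isomorphisms between constituents of generic principal series (Lemma \ref{OS}).

\begin{theo0}[Theorems \ref{formula} and \ref{invariance}]\label{intro3}
Let $\eta\in\Wcal^n(L)$ have weight $\mu$.\\
(i) We have $[X_\eta]=\sum_{\lambda\in O(\mu)}m(\mu,\lambda)\,C_{\eta_\lambda}$.\\
(ii) Each move $s_i*$ carries $C_\eta$ to $C_{s_i*\eta}$ away from the locus where $\delta_i\sim\eps^{\pm1}\delta_{i+1}$. This locus is empty unless $s_i*\eta=\eta$.\\
(iii) For $(r,\delta)$ in a Zariski-dense subset of $Z_\eta$, every parameter $\delta'$ of $r$ satisfies $\delta'\approx\delta$.
\end{theo0}

Parts (i) and (ii) give a Breuil--M\'ezard formula on $\Spec\widehat\Ocal_{\Xfrak,r}$ for every $r$ (Corollary \ref{everyr}). Part (iii) says that a general Galois representation on $Z_\eta$ determines the class of $\eta$. So the $Z_\eta$ play the part of the components of the reduced Emerton--Gee stack \cite{EG}, and the $C_\eta$ play the part of the Breuil--M\'ezard cycles. All these results are local. We prove nothing about the automorphy of the components of $X$, nor about its normality at points which are not good.

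Theorem \ref{intro1} was proved in \cite[Th.~4.3.9]{BHS} for crystalline $r$ with distinct Hodge--Tate weights. The local model of \cite{BHS} was extended to repeated integral weights by Wu \cite{Wu}, and to distinct non-integral weights by Qian \cite{Qian}, who used it to determine local companion points. There are versions for parabolic filtrations \cite{BD}, for representations with maximal monodromy \cite{He} and for other groups \cite{CMQ}. Fruttidoro \cite{Fr} studied non-regular parameters in rank two, where the fibres over $\Wcal^2$ are equidimensional and those over $\Tcal^2$ are not.

Here is an outline of the proofs. The local model of \cite{BHS} rests on the formal smoothness of the map which sends a triangulated module over $\Rcal[1/t]$ to its filtered $\mathrm B_{\dR}$-representation. At non-generic points this map need not be smooth. We therefore give up the triangulation. Starting from $M=D(r)[1/t]$, we take a maximal subobject $M_1$ which is de Rham up to twist, then a maximal such subobject of $M/M_1$, and so on. We only deform this filtration in ways which keep its graded pieces de Rham up to the same twists.

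\begin{theo0}[Theorem \ref{smooth}]\label{intro4}
For any trianguline $M$, the map which sends such a deformation to the pair formed by its graded module and its filtered $\mathrm B_{\dR}$-representation is formally smooth.
\end{theo0}

The reason is that, by Tate duality, an obstruction would produce a de Rham subobject larger than a maximal one. This use of a maximal subobject is modelled on the stratification of nilpotent varieties of quivers by Lusztig \cite{Lu} and Bozec \cite{Bo}. Theorem \ref{intro4} bounds the dimension of any family of trianguline representations of fixed weight. When the bound is attained, the graded module sweeps out a whole component of the moduli of Weil--Deligne representations. This gives Theorem \ref{intro2}. At good points we show that the local model of \cite{BHS} holds again, for all weights. Identities of cycles can be checked at good points, and this leads to Theorems \ref{intro3} and \ref{intro1}.

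\medskip
\noindent{\bf Notations:} The set $\Sigma$ of embeddings $K\hookrightarrow L$ has $d$ elements. Points of rigid spaces are closed points, and we enlarge $L$ when needed to make them rational. For $k\in\Z^\Sigma$, $z^k$ is the algebraic character $\prod_\tau\tau^{k_\tau}$. The weight of a character $\chi$ is $\wt\chi\in L^\Sigma$. It is the Sen weight of $\Rcal(\chi)$, and $\wt\eps=(1,\dots,1)$. A \emph{parameter} of $r$ is the parameter of a triangulation of $D(r)$. We write $\Tcal^n_\eta$ for the fibre of $\Tcal^n$ over $\eta$. If $\delta$ has weight $\mu$ and $\lambda-\mu$ is integral, we set $\delta_\lambda:=\delta z^{\lambda-\mu}$.

The space $X$ is reduced and equidimensional of dimension $e+dn$ \cite[Th.~2.6]{BHS1}. Regularity of $\delta$ is as in \cite[\S3.7]{BHS}; it holds if no $\delta_i/\delta_j$ with $i\ne j$ has integral weight. Fibres are scheme-theoretic, and $[Y]$ is the cycle of $Y$. Cycles on rigid spaces are locally finite sums. The letter $A$ denotes a local Artinian $L$-algebra with residue field $L$. The numbering of \cite{BHS} is that of its arXiv version of February 2017.

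\section{Characteristic cycles for an arbitrary weight}\label{cycles}

We attach a scheme $S$ to any weight and compute the cycles of the zero fibres of its components. For regular integral weights this is contained in \cite[\S2]{BHS}. The case of partial flags is also studied in \cite{Wu}.

\subsection{The scheme $S$}\label{schemeS}

We define $S$ and list its components.

Fix $\mu=(\mu_{\tau,i})\in(L^n)^\Sigma$. For $\tau\in\Sigma$ and $c\in L/\Z$, let $V_{\tau,c}$ be the vector space with ordered basis the $e_{\tau,i}$ such that $\mu_{\tau,i}\in c$. Let $G:=\prod_{\tau,c}\GL(V_{\tau,c})$. Let $B$ be its upper triangular subgroup, $\lieb$ the Lie algebra of $B$, $\liet=(\mathbb A^n)^\Sigma$ the diagonal subalgebra and $\Scal$ the Weyl group. Set $O(\mu):=\Scal\mu$.

Each class $c$ is totally ordered, as a $\Z$-torsor. An element $\lambda\in O(\mu)$ defines increasing filtrations
$$F^\lambda_hV_{\tau,c}:=\langle e_{\tau,i}\in V_{\tau,c}:\lambda_{\tau,i}\le h\rangle\qquad(h\in c).$$
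Let $\Fcal$ be the partial flag variety $GF^\mu$. Its $B$-orbits are the cells $\Fcal_\lambda:=BF^\lambda$. Set
$$S:=\{(\nu,F)\in\lieb\times\Fcal:\nu F\subset F\},$$
and let $\kappa:S\to\liet$ be the diagonal part of $\nu$.

Over $\Fcal_\lambda$, the scheme $S$ is a vector bundle whose fibre is the Lie algebra of the stabilizer in $B$. Its total space has dimension $\dim B$ and maps smoothly onto $\liet$. Let $S_\lambda$ be its reduced closure, and let $\Lambda_\lambda$ be the reduced closure of its intersection with $\kappa^{-1}(0)$. The $S_\lambda$ are the irreducible components of $S$. The $\Lambda_\lambda$ are those of $\kappa^{-1}(0)$, and have dimension $\dim B-dn$. Let $\overline S_\lambda$ be the scheme-theoretic fibre of $S_\lambda$ over $0\in\liet$.

On $S_\lambda$ we have, for all $\tau$, $c$ and $h\in c$:
\begin{equation}\label{charpoly}
\det\big(T-\nu\mid\gr^F_hV_{\tau,c}\big)=\prod_{i:\,\lambda_{\tau,i}=h}(T-\kappa_{\tau,i}).
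\end{equation}
Since every component surjects onto $\liet$, the component $S_\lambda$ is the only one on which all these identities hold.

\subsection{Multiplicities}

We compute $[\overline S_\lambda]$ by reducing to complete flags.

Let $\Delta(\lambda)$ and $\LL(\lambda)$ be the Verma module and the simple module of $\mathfrak{gl}_n^\Sigma$ of highest weight $\lambda-\rho$. Set $m(\lambda,\lambda'):=[\Delta(\lambda):\LL(\lambda')]$ for $\lambda,\lambda'\in O(\mu)$. This matrix is unitriangular for the Bruhat order.

\begin{prop}\label{CCprop}
There is a unitriangular matrix of integers $a(\lambda,\lambda')\ge0$ such that
$$[\overline S_\lambda]=\sum_{\lambda',\lambda''}m(\lambda,\lambda')\,a(\lambda',\lambda'')\,[\Lambda_{\lambda''}].$$
If $\lambda_{\tau,i}-\lambda_{\tau,i+1}\in\Z_{>0}$ and $a(\lambda,\lambda')\ne0$, then $\lambda'_{\tau,i}-\lambda'_{\tau,i+1}\in\Z_{>0}$.
\end{prop}

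\begin{proof}
Let $\mu^-\in O(\mu)$ be the element whose entries weakly increase along the basis of each $V_{\tau,c}$. Call $w\in\Scal$ \emph{minimal} if it is the shortest element sending $\mu^-$ to $w\mu^-$. Define $S'$, $S'_w$, $\overline{S'_w}$ and $\Lambda'_w$ as above, with $\Fcal$ replaced by $G/B$. Then $G\times^BS'$ is the scheme $\tilde\lieg\times_\lieg\tilde\lieg$ of \cite[\S2]{BHS}.

Let $\Delta_w$ and $\LL_w$ be the Verma module and the simple module of $\lieg=\mathrm{Lie}\,G$ of highest weight $-w\rho_G-\rho_G$. We use two known results.

First, by \cite{Gi} and \cite{BR} (see \cite[Prop.~2.4.6, Th.~2.4.7]{BHS}), the characteristic cycle is an additive map with
$$\CC(\Delta_w)=[\overline{S'_w}],\qquad\CC(\LL_w)=\sum_{w'\preceq w}a_{w,w'}[\Lambda'_{w'}],\qquad a_{w,w'}\geq 0,\quad a_{w,w}=1.$$
The second cycle is that of the intersection complex of $\overline{BwB/B}$.

Second, the map of Grothendieck groups $[\Delta_w]\mapsto[\Delta(w\mu^-)]$ sends $[\LL_w]$ to $[\LL(w\mu^-)]$ if $w$ is minimal, and to $0$ otherwise. This follows from Soergel's theorem that multiplicities depend only on the integral Weyl group \cite{So}, and from translation to the walls \cite[\S\S7.6--7.9]{Hu}.

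Let $\pi:S'\to S$ be the projection. Let $S^{\reg}\subset S$ be the open set where $\nu$ is a regular endomorphism of each $\gr^F_hV_{\tau,c}$. It meets every $\Lambda_\lambda$, as one sees in the fibre over $F^\lambda$. A flag stable under a regular endomorphism is determined, scheme-theoretically, by the ordered list of its diagonal entries. On $S'_w$ this list is a fixed permutation of $\kappa$. So $S'_w\to S$ is a closed immersion over $S^{\reg}$. It factors through $S_{w\mu^-}$, and both schemes are integral of the same dimension. Hence $S'_w\to S_{w\mu^-}$ is an isomorphism over $S^{\reg}$, and
$$\pi_*[\overline{S'_w}]=[\overline S_{w\mu^-}].$$

If $w$ is minimal, $\pi$ maps $\Lambda'_w$ birationally onto $\Lambda_{w\mu^-}$. Otherwise $ws\prec w$ for a simple reflection $s$ fixing $\mu^-$. Then $\overline{BwB/B}$ and its conormal variety $\Lambda'_w$ are unions of lines of type $s$, so $\pi_*[\Lambda'_w]=0$.

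It follows that the linear map $[\Delta(\lambda)]\mapsto[\overline S_\lambda]$ sends $[\LL(w\mu^-)]$, for $w$ minimal, to
$$\pi_*\CC(\LL_w)=\sum_{w'\text{ minimal}}a_{w,w'}[\Lambda_{w'\mu^-}].$$
This proves the formula, with $a(w\mu^-,w'\mu^-):=a_{w,w'}$ for $w,w'$ minimal.

For the last assertion, let $s\in\Scal$ be the simple reflection which exchanges $(\tau,i)$ and $(\tau,i+1)$. Write $\lambda=w\mu^-$ and $\lambda'=w'\mu^-$ with $w,w'$ minimal. Then $sw\prec w$, so $\overline{BwB/B}$ is stable under the minimal parabolic subgroup of type $s$. The same holds for every component of the characteristic cycle of its intersection complex. Hence $sw'\prec w'$, and $\lambda'_{\tau,i}\ge\lambda'_{\tau,i+1}$. Equality would contradict the minimality of $w'$.
\end{proof}

\section{Deformations of filtered $(\varphi,\Gamma_K)$-modules over $\Rcal[\frac1t]$}

We prove the smoothness theorem and draw from it a bound on dimensions.

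\subsection{Preliminaries}\label{prelim}

We collect what we need from $p$-adic Hodge theory.

Let $\Ccal$ be the category of $(\varphi,\Gamma_K)$-modules over $\Rcal[1/t]$. It is equivalent to the category of $L\otimes_{\Qp}\mathrm B_e$-representations of $\Gcal_K$, and likewise with coefficients in $A$ (\cite{Be}, \cite[proof of Prop.~3.5.1]{BHS}). It is an abelian tensor category. The subobjects of $D[1/t]$ correspond to the saturated submodules of $D$. We have $E(\chi)\simeq E(\chi')$ if and only if $\chi\sim\chi'$. An object is \emph{trianguline} if its Jordan--H\"older factors are of the form $E(\chi)$, and a \emph{triangulation} is a Jordan--H\"older filtration of such an object.

An object $M$ has a $\mathrm B_{\dR}$-representation $W(M)$. A module $D$ over $\Rcal$ is the same as the object $M=D[1/t]$ together with a stable $\mathrm B_{\dR}^+$-lattice $W^+\subset W(M)$. This too holds with coefficients in $A$: the proof of \cite[Prop.~3.5.1]{BHS} makes no use of the weights.

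Let $M$ be trianguline. For each $\tau$ and each class $c\in L/\Z$ of $\tau$-weights, choose a character $\chi$ with $\wt_\tau\chi\in c$. Let $V_{\tau,c}(M)$ be the $\tau$-part of Fontaine's module $D_{\mathrm{pdR}}(W(M(\chi^{-1})))$. Then $V(M):=\bigoplus V_{\tau,c}(M)$ is a graded $L$-vector space with a graded nilpotent endomorphism $\nu$. A representation over $\mathrm B_{\dR}$ or $\mathrm B_{\dR}^+$ with no integral weight has no cohomology. So $W(M)$, its deformations and their lattices decompose according to $(\tau,c)$. Applying Fontaine's theory \cite{Fo} to each summand, in the form given in \cite[Lem.~3.1.4, 3.2.2, 3.3.6, 3.7.5 and \S3.4]{BHS}, gives the following.

\begin{itemize}
\item[(F1)] The functor $V$ is exact. It identifies the deformations of $W(M)$ with those of the graded pair $(V(M),\nu)$.
\item[(F2)] The free stable lattices in a deformation over $A$ correspond, compatibly with subquotients, to the $\nu$-stable increasing filtrations $(F_h)_{h\in c}$ of the $V_{\tau,c}$ with free graded pieces. The Sen polynomial at $\tau$ is $\prod_{c}\prod_{h\in c}\det(T-h-\nu\mid\gr_h^FV_{\tau,c})$.
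\item[(F3)] If $\chi_A$ deforms $\chi$, then $\nu$ acts on $V(E(\chi_A))$ by $\wt\chi_A-\wt\chi$.
\item[(F4)] The group $H^1(\Gcal_K,W(\iHom(M,M')))$ is the cokernel of $[\,\cdot\,,\nu]$ on the space of graded maps $V(M)\to V(M')$. The same holds for the subobjects of $\iHom(M,M')$ defined by filtrations.
\end{itemize}

We say that a trianguline $M$ is \emph{twisted de Rham} if $W(M(\chi^{-1}))$ is trivial for some character $\chi$. Equivalently, $\nu=0$ and only one class $c$ occurs for each $\tau$.

All the deformation groupoids below satisfy the Rim--Schlessinger conditions, and have finite dimensional spaces of tangent vectors and of infinitesimal automorphisms. So they have hulls. The \emph{dimension} of such a groupoid is the Krull dimension of its hull minus the dimension of its infinitesimal automorphisms. For the completion of a quotient stack $[Y/H]$ at $y$ it is $\dim_yY-\dim H$. A formally smooth morphism makes one hull a power series ring over the other. Its \emph{relative dimension} is the difference of the two dimensions, and is unchanged by base change.

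\subsection{A duality}

We identify the obstruction to smoothness.

For $M\in\Ccal$, write $H^i(M)$ for the cohomology of the corresponding $\mathrm B_e$-representation, and set
$$Q(M):=\coker\big(H^1(M)\longrightarrow H^1(\Gcal_K,W(M))\big).$$

\begin{lem}\label{duality}
(i) We have $H^2(M)=0$ and $\dim H^1(M)-\dim H^0(M)=d\rk M$.\\
(ii) We have $Q(E(\eps))\simeq L$, and the pairing $\Hom(M,E(\eps))\times Q(M)\to L$ is perfect. In particular $Q$ is right exact.\\
(iii) The linear form $H^1(\Gcal_K,W(E(\eps)))\simeq L^\Sigma\to Q(E(\eps))$ is nonzero on each factor.
\end{lem}

\begin{proof}
Write $M=D[1/t]$, and let $W^+\subset W=W(M)$ be the lattice of $D$. By \cite[\S2.1]{Na1} and \cite[\S5]{Na2} there is a functorial long exact sequence
\begin{equation}\label{les}
\cdots\to H^i(D)\to H^i(M)\oplus H^i(\Gcal_K,W^+)\to H^i(\Gcal_K,W)\to H^{i+1}(D)\to\cdots.
\end{equation}
Let $N$ be large with respect to the integral Sen weights of $D$. Then $t^NW^+$ has no cohomology, and $t^{-N}W^+$ has the same cohomology as $W$. So (\ref{les}) gives $H^i(M)=H^i(t^{-N}D)$. Now use the Euler characteristic formula and Tate duality \cite{Liu}. The group $H^2(t^{-N}D)$ is dual to $H^0(t^ND^\vee(\eps))$, which vanishes for large $N$. This proves (i).

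Applied to $t^ND$, the sequence gives $Q(M)\simeq H^2(t^ND)$. This is dual to $\Hom(t^ND,\Rcal(\eps))$, which equals $\Hom(M,E(\eps))$ for large $N$. For $D=\Rcal(\eps)$ one can take $N=0$, so $Q(E(\eps))=H^2(\Rcal(\eps))=L$. By functoriality the pairing in (ii) is Tate's pairing.

The form in (iii) is obtained by extension of scalars from a nonzero $\Qp$-linear form on the $K$-line $H^1(\Gcal_K,\mathrm B_{\dR}(1))$. Such a form is $x\mapsto\tr_{K/\Qp}(bx)$ with $b\ne0$.
\end{proof}

Let $M_\bullet$ be a filtration of $M$ by subobjects. Let $\Pcal\subset\iEnd(M)$ be the subobject of endomorphisms which preserve it, and let $\Ncal\subset\Pcal$ consist of those which vanish on $\gr M$. Let $\Def(M,M_\bullet)$ be the groupoid of deformations of the filtered object. By the usual computation with cocycles, its infinitesimal automorphisms, tangent vectors and obstructions are given by $H^0(\Pcal)$, $H^1(\Pcal)$ and $H^2(\Pcal)$. So Lemma \ref{duality}(i) shows that $\Def(M,M_\bullet)$ is formally smooth of dimension $d\rk\Pcal$. It also shows that the morphism
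\begin{equation}\label{togr}
\Def(M,M_\bullet)\longrightarrow\Def(\gr M):=\prod_a\Def(\gr_aM)
\end{equation}
is formally smooth of relative dimension $d\rk\Ncal$.

Suppose that $M=D(r)[1/t]$ with $r\in\Xfrak(L)$. We set
$$\Def(r,M_\bullet):=\Spf\widehat\Ocal_{\Xfrak,r}\times_{\Def(M)}\Def(M,M_\bullet).$$
By \cite[\S3.6]{BHS}, it is formally smooth of relative dimension $n^2$ over
\begin{equation}\label{addlattice}
\Def(M,M_\bullet)\times_{\Def(W)}\Def(W^+).
\end{equation}

\subsection{The smoothness theorem}

We show that a well-chosen filtration removes the obstruction.

\begin{defn}
A filtration $0=M_0\subsetneq\cdots\subsetneq M_s=M$ of a trianguline object is \emph{adapted} if each $\gr_aM$ is maximal among the twisted de Rham subobjects of $M/M_{a-1}$.
\end{defn}

Adapted filtrations exist, since every $E(\chi)$ is twisted de Rham. Fix one. Set $n_a:=\rk\gr_aM$, $W_\bullet:=W(M_\bullet)$ and $V:=V(M)$. Let $H$ be the group of graded automorphisms of $V$ which preserve $V(M_\bullet)$. Let $\lieh$ be its Lie algebra and $\lieu$ that of its unipotent radical. The Levi quotient of $H$ is $\prod_\tau\prod_a\GL_{n_a}$.

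A superscript $\dR$ on a deformation groupoid means that we require $\nu=0$ on the graded pieces. By (F1), $\Def^{\dR}(W,W_\bullet)$ is the completion of $[\lieu/H]$ at $\nu$.

\begin{theo}\label{smooth}
If $M_\bullet$ is adapted, the morphism
$$\Def^{\dR}(M,M_\bullet)\longrightarrow\Def^{\dR}(\gr M)\times\Def^{\dR}(W,W_\bullet)$$
is formally smooth of relative dimension $d\rk\Pcal$.
\end{theo}

\begin{proof}
By (F4), $Q(\Ncal)$ is a quotient of $\lieu/[\lieu,\nu]$. We first claim that
\begin{equation}\label{claim}
[\lieh,\nu]\subset\lieu\quad\text{surjects onto }Q(\Ncal).
\end{equation}
We use induction on $s$. Put $M':=M_1$ and $M'':=M/M_1$, with spaces $V'$ and $V''$. The object $\Ncal$ is an extension of its analogue for $M''$ by $\Ncal':=\iHom(M'',M')$. The algebra $\lieh$ surjects onto its analogue for $M''$, and $Q$ is right exact. So it is enough to show that $Q(\Ncal')$ is spanned by the $[g,\nu]$, where $g$ runs through the graded maps $V\to V'$.

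The operator $\nu$ vanishes on $V'$, so it induces a map $\overline\nu:V''\to V$, and $[g,\nu]=g\overline\nu$. Let $f\in\Hom(\Ncal',E(\eps))$ be orthogonal to all these elements. View $f$ as a morphism $M'\to M''(\eps)$. A trivialization of $W(E(\eps))$ identifies $V(M''(\eps))$ with $V''$, so $f$ induces a graded map $V(f):V'\to V''$. By Lemma \ref{duality}(iii) there are constants $b_\tau\ne0$ such that
$$0=\langle f,g\overline\nu\rangle=\sum_\tau b_\tau\tr\big(g_\tau\,\overline\nu_\tau\,V(f)_\tau\big)\quad\text{for all }g.$$
Hence $\overline\nu\,V(f)=0$.

Let $M^+\subset M$ be the preimage of $f(M')(\eps^{-1})\subset M''$. We have just shown that $\nu=0$ on $V(M^+)$. Moreover $M^+$ has the same classes of weights as $M'$. So $M^+$ is twisted de Rham. By maximality $M^+=M'$, that is, $f=0$. Lemma \ref{duality}(ii) now gives (\ref{claim}).

Let $A\to A_0$ be a surjection with one-dimensional kernel. Suppose given an object $M_{A_0}$ of the source, a lift of $\gr M_{A_0}$ to $A$, and a lift $(V_A,\nu_A)$ of the filtered pair $(V(M_{A_0}),\nu)$, both satisfying the condition $\dR$. By (\ref{togr}) there is a filtered lift $M_A$ of $M_{A_0}$ with the given graded object. Identify $V(M_A)$ with $V_A$ as filtered graded modules, compatibly with reduction to $A_0$. The two operators then differ by an element $u\in\lieu$.

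We have two ways of changing $u$. Changing the identification adds to $u$ an arbitrary element of $[\lieh,\nu]$. Changing $M_A$ by a class in $H^1(\Ncal)$ preserves $\gr M_A$, and changes $u$ by the image of this class in $\lieu/[\lieu,\nu]$. By (\ref{claim}) we can arrange that $u=0$. This proves formal smoothness.

Finally, the source has relative dimension $d\rk\Ncal$ over $\Def^{\dR}(\gr M)$ by (\ref{togr}), and $[\lieu/H]$ has dimension $-d\sum n_a^2$. So the relative dimension is $d\rk\Ncal+d\sum n_a^2=d\rk\Pcal$.
\end{proof}

\subsection{De Rham objects and good objects}\label{WD}

We describe the factor $\Def^{\dR}(\gr M)$, and we show that good objects are unobstructed.

The $p$-adic monodromy theorem identifies the objects of $\Ccal$ such that $W(M)$ is trivial with $(\varphi,N,\Gcal_K)$-modules \cite[\S2.3]{Be}. For $L$ large enough these are the same as Weil--Deligne representations \cite[Prop.~4.1]{BS}. The equivalence is $L$-linear and exact, so it identifies deformations. We apply it to each $\gr_aM$ after a twist. We use the same twist for pieces whose weights are congruent modulo $\Z^\Sigma$.

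Here inertia acts through characters which extend to the Weil group. Decomposing under inertia, we find that $\Def^{\dR}(\gr M)$ is a product of completions of stacks $[\Vcal_k/\GL_k]$, where
$$\Vcal_k:=\{(\Phi,N)\in\GL_k\times\mathfrak{gl}_k:\Phi N\Phi^{-1}=q^{-1}N\}$$
and $q$ is the cardinality of the residue field of $K$. The operator $N$ is nilpotent. For fixed $N$, the possible $\Phi$ form a torsor under its centralizer, which is connected. So each Jordan type $(k_1,\dots,k_l)$ defines an irreducible locally closed subset of dimension $k^2$. By counting dimensions, the sums of $l$ unramified twists of the special Weil--Deligne representations of dimensions $k_1,\dots,k_l$ are dense in this subset. We obtain:

\begin{lem}\label{genericWD}
The groupoid $\Def^{\dR}(\gr M)$ has dimension $0$. At each geometric generic point of its hull, the Weil--Deligne representations are sums of special ones, with algebraically independent unramified twists.
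\end{lem}

\begin{cor}\label{bound}
Let $r\in\Xfrak(L)$ be trianguline and let $M_\bullet$ be an adapted filtration of $D(r)[1/t]$. The hull of $\Def^{\dR}(r,M_\bullet)$ has dimension at most $e$, and is a power series ring over the hull of $\Def^{\dR}(\gr M)\times\Fcal'$ for a groupoid $\Fcal'$. In particular it is flat over the hull of $\Def^{\dR}(\gr M)$.
\end{cor}

\begin{proof}
Take $\Fcal':=\Def^{\dR}(W,W_\bullet)\times_{\Def(W)}\Def(W^+)$. By Theorem \ref{smooth} and (\ref{addlattice}), the groupoid $\Def^{\dR}(r,M_\bullet)$ is formally smooth of relative dimension $n^2+d\rk\Pcal$ over $\Def^{\dR}(\gr M)\times\Fcal'$. It has no automorphisms.

By (F2), $\Fcal'$ is a completion of $[Y/H]$, where $Y$ is the scheme of pairs $(\nu,F)$ with $\nu\in\lieu$ and $F$ a $\nu$-stable filtration of a fixed type. The group $H$ has finitely many orbits on these filtrations. If $\lieq$ is the stabilizer of $F$, the part of $Y$ over the orbit of $F$ has dimension
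$$\dim H-\dim(\lieh\cap\lieq)+\dim(\lieu\cap\lieq).$$
Now $(\lieh\cap\lieq)/(\lieu\cap\lieq)$ is a parabolic subalgebra of $\lieh/\lieu$. So $\dim\Fcal'\le-d\sum n_a(n_a+1)/2$. We conclude because $\rk\Pcal-\sum n_a(n_a+1)/2=n(n-1)/2$.
\end{proof}

A special object of rank $k$ has a unique triangulation. Its factors, from the socle upwards, are $E(\chi\eps^{k-1}),\dots,E(\chi\eps),E(\chi)$ for some $\chi$. As in the introduction, $M$ is \emph{good} if it is multiplicity free and has a filtration with special graded pieces, such that any two factors $E(\chi)$, $E(\eps\chi)$ lie in the same piece. A generic trianguline representation is good.

\begin{lem}\label{criterion}
Suppose that $M$ is trianguline and multiplicity free. Suppose that it has a filtration with twisted de Rham graded pieces such that $\Hom(\gr M,\gr M(\eps))=0$. Then $M$ is good.
\end{lem}

\begin{proof}
A Weil--Deligne representation whose Weil group representation is a sum of distinct characters is a direct sum of special ones. So $\gr M$ is a direct sum of special objects $P_b$, and the filtration can be refined to one with these graded pieces. Suppose that $E(\eps\chi)$ occurs in $P_b$ and $E(\chi)$ occurs in $P_{b'}$, with $b\ne b'$. Since $M$ is multiplicity free, $E(\eps\chi)$ is the top factor of $P_b$ and $E(\chi)$ is the socle of $P_{b'}$. This gives a nonzero map $P_b\to P_{b'}(\eps)$, a contradiction.
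\end{proof}

\begin{lem}\label{Qzero}
Let $M$ be good and let $\Bcal\subset\iEnd(M)$ be the stabilizer of any triangulation. Let $\Bcal'\subset\Bcal$ be a subobject such that $\Bcal/\Bcal'$ has no factor $E(\eps^j)$ with $j\in\Z$. Then $Q(\Bcal')=0$. In particular $Q(\Bcal)=0$.
\end{lem}

\begin{proof}
The filtration with special pieces $P_b$ induces filtrations on $\iEnd(M)$, $\Bcal$ and $\Bcal'$. By Lemma \ref{duality}(ii), it is enough to show that no graded piece of $\Bcal'$ maps onto $E(\eps)$.

A piece of nonzero degree embeds in $\bigoplus_{b\neq b'}\iHom(P_b,P_{b'})$, which has no factor $E(\eps)$.

The piece of degree $0$ of $\Bcal$ is $\bigoplus_b\Bcal_b$, where $\Bcal_b\subset\iEnd(P_b)$ is the stabilizer of the triangulation of $P_b$. This can be checked after applying $W$, where the two filtrations can be split simultaneously as filtrations of modules. All factors of $\Bcal_b$ are of the form $E(\eps^j)$, so $\Bcal'$ has the same piece of degree $0$. The Weil--Deligne representation of $\Bcal_b$ is the space of upper triangular matrices, with monodromy the bracket with a regular nilpotent element. The cokernel of the monodromy is the space of diagonal matrices, on which the Weil group acts trivially. Hence $\Hom(\Bcal_b,E(\eps))=0$.
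\end{proof}

\section{The fibres of the weight map}

We prove that good points are dense in every fibre $X_\eta$, and we describe $X$ near them.

Call $(r,\delta)\in\Xfrak\times\Tcal^n$ \emph{admissible} if $D(r)[1/t]$ has a triangulation with graded pieces $E(\delta_1),\dots,E(\delta_n)$, and if for each $\tau$ the Sen polynomial of $r$ at $\tau$ is $\prod_i(T-\wt_\tau\delta_i)$. Every point of $X$ is admissible (\cite[Th.~6.3.13]{KPX}, \cite[Prop.~2.9]{BHS1}). A \emph{good point} is an admissible point with $r$ good.

Let $\eta$ have weight $\mu$. Consider the pairs $(\sigma,\lambda)$ where $\sigma$ is a permutation of $\{1,\dots,n\}$, each $\lambda_\tau$ is a rearrangement of $\mu_\tau$, and $\lambda_i-\mu_{\sigma(i)}\in\Z^\Sigma$ for all $i$. Such a pair defines an isomorphism
$$j:\Tcal^n_\eta\longrightarrow\Tcal^n_{j(\eta)},\qquad\delta\longmapsto\big(\delta_{\sigma(i)}z^{\lambda_i-\mu_{\sigma(i)}}\big)_i.$$
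We call these finitely many maps \emph{rearrangements}. If $(r,\delta)$ is admissible, every parameter of $r$ is a rearrangement of $\delta$. For fixed $r$ and $\eta$, only finitely many $(r,\delta)$ with $\delta\in\Tcal^n_\eta$ are admissible.

\subsection{Spaces of triangulations}

We parametrize triangulations by their Pl\"ucker coordinates. Similar constructions appear in \cite[\S6.3]{KPX}, \cite[\S5.3]{EGH} and \cite{Qian}.

By \cite[\S4.4]{KPX}, the cohomology of a family $\Ecal$ of $(\varphi,\Gamma_K)$-modules is a perfect complex, commutes with base change and satisfies Tate duality. So, after any base change, $H^0(\Ecal)$ is the dual of the coherent sheaf $H^2(\Ecal^\vee(\eps))$. This has two consequences. The vanishing of an invariant section is a closed condition. And the invariant sections of twists of $\Ecal$ by line bundles which are nonzero at each point are parametrized by a space projective over the base.

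Let $\Dcal$ and $\delta_i$ be the universal objects on $\Xfrak\times\Tcal^n$, and let $N\ge0$. Let $\Ycal_N$ be the space of tuples $(v_1,\dots,v_n)$ of such sections of the families $t^{-N}(\wedge^i\Dcal)((\delta_1\cdots\delta_i)^{-1})$ which satisfy the Pl\"ucker equations of the flag variety. It is projective over $\Xfrak\times\Tcal^n$. Its image is closed, hence contains $X$.

A nonzero morphism in $\Ccal$ whose source has rank one is a split injection of modules. So an $A$-point of $\Ycal_N$ defines a triangulation of $D(r_A)[1/t]$ with graded pieces $E(\delta_{A,i})$, and is determined by it. Conversely, such a triangulation defines sections $v_i$ after inverting $t$. By the proof of Lemma \ref{duality}, their poles are bounded in terms of the weights of $r$ and $\delta$ only.

Let $\Ycal^{\sat}\subset\Ycal_0$ be the locus where the $v_i$ generate saturated submodules. Locally on the base, each $v_i$ is a section of a vector bundle on a relative annulus. Its zero locus is $\varphi$-invariant and contained in $t=0$, and each component of $t=0$ is finite over the base. So $\Ycal^{\sat}$ is Zariski open, and over it the flag is a flag of subbundles. We have shown:

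\begin{lem}\label{Yspaces}
(i) Let $M_\bullet$ be a triangulation of $D(r)[1/t]$ with graded pieces $E(\delta_i)$. For $N$ large, $(r,\delta,M_\bullet)$ is a point of $\Ycal_N$, and the completion of $\Ycal_N$ at this point is $\Def(r,M_\bullet)$.\\
(ii) The points of $\Ycal^{\sat}$ over $(r,\delta)$ are the triangulations of $D(r)$ of parameter $\delta$. They form a filtration of $\Dcal$ over $\Ycal^{\sat}$ whose graded pieces are families of $(\varphi,\Gamma_K)$-modules.
\end{lem}

\begin{lem}\label{constancy}
Let $\Ecal$ be a family of $(\varphi,\Gamma_K)$-modules with constant Sen weights on a reduced affinoid $Y$. For $y$ in a dense Zariski-open subset, and for every Artinian quotient $A$ of $\Ocal_{Y,y}$, the maps
$$H^0(\Ecal_A[1/t])\to H^0(\Ecal_y[1/t])\quad\text{and}\quad H^0(\Gcal_K,W(\Ecal_A[1/t]))\to H^0(\Gcal_K,W(\Ecal_y[1/t]))$$
are surjective.
\end{lem}

\begin{proof}
Let $N$ be large with respect to the weights. Consider the perfect complex $R\Gamma(t^{-N}\Ecal)$ and the cone of $R\Gamma(t^N\Ecal)\to R\Gamma(t^{-N}\Ecal)$. By (\ref{les}), the two groups over $A$ are the $H^0$ of the derived base changes of these complexes. Take the locus where all their cohomology sheaves are locally free.
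\end{proof}

\subsection{Density of good points}

We apply Corollary \ref{bound} at a well-chosen point of a family.

\begin{theo}\label{dense}
Let $Z\subset\Xfrak\times\Tcal^n_\eta$ be an irreducible closed analytic subset all of whose points are admissible. Then $\dim Z\le e$. If equality holds, the good points are Zariski dense in $Z$.
\end{theo}

\begin{proof}
Let $U$ be a nonempty smooth connected affinoid open subset of $Z$. After enlarging $L$, we may assume that $U(L)$ is nonempty. It is then an $L$-analytic manifold of dimension $\dim Z$. We show that $\dim U\le e$, and that in case of equality $U$ contains a good point. For each class modulo $\Z^\Sigma$ of the weights $\wt\eta_i$, fix a character $\chi$ with weight in that class.

\noindent{\bf Step 1: choice of a point.}
For each rearrangement $j$, let $Y_j\to U$ be the pull-back of $\Ycal^{\sat}$ along $(r,\delta)\mapsto(r,j(\delta))$. Each decomposition $n=\sum n_a$ coarsens the triangulation over $Y_j$ into a filtration, with graded pieces $\Dcal_a$. Consider the finitely many families $\Dcal_a(\chi^{-1})$ and $\iHom(\Dcal_a,\Dcal_b(\eps))$ obtained in this way. They have constant Sen weights.

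The space $Y_j$ is a countable union of affinoids. By noetherian induction on each of them, we can cover $Y_j$ by countably many smooth strata $Y$ with two properties:
\begin{itemize}
\item the differential of $Y\to U$ has constant rank;
\item the conclusion of Lemma \ref{constancy} holds at every point of $Y$, for the restriction to $Y$ of each of our families.
\end{itemize}
If the rank is less than $\dim U$, the image of $Y(L)$ has measure zero in $U(L)$. Choose $x=(r,\delta)\in U(L)$ outside all these images. Choose it also outside every locus $\delta_i\sim\delta_{i'}$ which is not the whole of $U$.

\noindent{\bf Step 2: the inequality.}
Choose an adapted filtration $M_\bullet$ of $M:=D(r)[1/t]$ and refine it to a triangulation. This defines an $L$-point $y$ of some stratum $Y$, lying over $x$. By the choice of $x$, the map $Y\to U$ is smooth at $y$. So it has a section through $y$ over $R:=\widehat\Ocal_{U,x}$.

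We obtain compatible deformations of $M_\bullet$ over the Artinian quotients $A$ of $R$. For a suitable $\chi$, the representation $W(\gr_aM(\chi^{-1}))$ is generated by its invariants. These lift to $A$ by the second property of $Y$, so $\nu=0$ on $V(\gr_aM_A)$. Hence we have a morphism
$$\Spf R\longrightarrow\Def^{\dR}(r,M_\bullet).$$
Let $R'$ be the hull of the target. The ring $R$ is finite over $\widehat\Ocal_{\Xfrak,r}$, because $U\to\Xfrak$ has finite fibres. So it is finite over $R'$, and $\dim U\le e$ by Corollary \ref{bound}.

\noindent{\bf Step 3: the case of equality.}
Suppose that $\dim U=e$. Then the kernel of $R'\to R$ is a minimal prime. By the flatness in Corollary \ref{bound}, it lies over a minimal prime of the hull of $\Def^{\dR}(\gr M)$. So the Weil--Deligne representations over $R$ attached to the $\gr_aM_A$ are, at the generic point of $R$, as in Lemma \ref{genericWD}.

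In particular the characters which occur in pieces with the same twist $\chi$ are pairwise distinct. So no relation $\delta_i\sim\delta_{i'}$ with $i\ne i'$ holds on the whole of $U$. By the choice of $x$, the object $M$ is multiplicity free.

Suppose that there is a nonzero morphism $\gr_aM\to\gr_bM(\eps)$. Then the two pieces have the same twist $\chi$. By the second property of $Y$ the morphism lifts to every $A$, and these lifts can be chosen compatibly since the modules of morphisms have finite length. We get a nonzero morphism of Weil--Deligne representations over the domain $R$. But there is no such morphism at the generic point. Indeed, different special summands have independent twists, and the top factor of a special object $P$ does not occur in $P(\eps)$.

So $\Hom(\gr M,\gr M(\eps))=0$, and $x$ is good by Lemma \ref{criterion}.
\end{proof}

\begin{cor}\label{equidim}
Each irreducible component of $X_\eta$ has dimension $e$, and the good points are Zariski dense in it.
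\end{cor}

\begin{proof}
It has dimension at least $\dim X-\dim\Wcal^n=e$. Apply Theorem \ref{dense}.
\end{proof}

\subsection{The local model at a good point}\label{model}

We extend \cite[Cor.~3.7.8]{BHS} to good points of arbitrary weight. To show that a component of the model lies in $X$ we algebraize it, as in \cite{Qian}.

Let $x=(r,\delta)$ be a good point. Let $\eta$ be the restriction of $\delta$ and $\mu$ its weight. Set $M:=D(r)[1/t]$. Let $M_\bullet$ be its triangulation with graded pieces $E(\delta_i)$, and let $\Bcal$ be the stabilizer of $M_\bullet$. Since $M$ is multiplicity free, $M_\bullet$ is unique and $\Hom(M_i,M/M_i)=0$. So each $M_i$ extends in at most one way to a deformation of $M$. Hence $\Def(r,M_\bullet)=\Spf R_x$ for a quotient $R_x$ of $\widehat\Ocal_{\Xfrak,r}$. An $A$-point of $R_x$ has a well-defined parameter $\delta_A$ which lifts $\delta$ \cite[Lem.~3.3.4]{BHS}.

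Choose bases of the $V_{\tau,c}(M)$ adapted to $M_\bullet$. By (F1) and (F2), the operator $\nu$ and the lattice $W^+$ define a point $s(x)=(\nu,F)$ of the scheme $S$ of \S\ref{schemeS}, with $\kappa=0$. We have $F\in\Fcal_\lambda$ if and only if the triangulation $M_\bullet\cap D(r)$ has parameter $\delta_\lambda$.

The morphism $\Def(M,M_\bullet)\to\Def(W,W_\bullet)$ has a formally smooth source. It is surjective on tangent spaces, because $Q(\Bcal)=0$ by Lemma \ref{Qzero}. So it is formally smooth. Its target is a completion of $[\lieb/B]$, so its relative dimension is $dn(n+1)/2$. By (\ref{addlattice}), the morphism
\begin{equation}\label{smoothmodel}
\Spf R_x\longrightarrow[S/B]^\wedge_{s(x)}
\end{equation}
is formally smooth of relative dimension $e+dn$. By (F3) it satisfies $\kappa=\wt\delta_A-\mu$.

Adding a choice of adapted bases gives a ring which is a power series ring over both $R_x$ and $\widehat\Ocal_{S,s(x)}$. So a $B$-stable closed subscheme $Y\subset S$ defines a closed subscheme $Y(x)\subset\Spec R_x$, which is empty if $s(x)\notin Y$. Since the local rings of $S$ are excellent, this operation preserves reducedness, codimension and multiplicities. If $Y$ is integral, a function which is nonzero on $Y$ is nonzero on every component of its completion.

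\begin{theo}\label{localmodel}
For $\lambda\in O(\mu)$ we have
$$\Spec\widehat\Ocal_{X,(r,\delta_\lambda)}=S_\lambda(x)\quad\text{and}\quad\Spec\widehat\Ocal_{X_{\eta_\lambda},(r,\delta_\lambda)}=\overline S_\lambda(x).$$
Here $\Spf R_x$ is embedded in $\Xfrak\times\Tcal^n$ by $(r_A,\delta_Az^{\lambda-\mu})$, and the left sides are empty if $(r,\delta_\lambda)\notin X$.
\end{theo}

\begin{proof}
We may assume that $\lambda=\mu$. The second equality follows from the first, because $\wt:\Wcal^n\to\liet$ is \'etale.

Take $N$ as in Lemma \ref{Yspaces}(i). The fibre of the projective morphism $\Ycal_N\to\Xfrak\times\Tcal^n$ over $x$ is one reduced point. So this morphism is a closed immersion over an affinoid neighbourhood of $x$, in which we now work. The space $\Ycal_N$ contains $X$, and by (\ref{smoothmodel}) it is equidimensional of dimension $\dim X$ at $x$. So near $x$ the space $X$ is a reduced union of components of $\Ycal_N$.

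Let $Y$ be a component of $\Ycal_N$ through $x$. We claim that $Y\subset X$ if and only if, on $Y$, the Sen polynomial at $\tau$ is $\prod_i(T-\wt_\tau\delta_i)$ for all $\tau$. The condition is necessary, since the points of $X$ are admissible. Conversely, assume it. For $i\neq j$ the function $\kappa_{\tau,i}-\kappa_{\tau,j}$ is nonzero on every component of $S$. So $\wt_\tau(\delta_i/\delta_j)$ is not constant on $Y$. Hence the points $(r',\delta')$ of $Y$ where none of these functions is an integer are Zariski dense. At such a point, $D(r')$ has a triangulation of some parameter $\delta'z^k$. Comparing Sen weights gives $k=0$, and $\delta'$ is regular. So $(r',\delta')\in X$, which proves the claim.

By (F2), (F3) and Hensel's lemma, the condition on Sen polynomials is equivalent over $R_x$ to the identities (\ref{charpoly}) for $\mu$. These hold on the components of $S_\mu(x)$ and on no other component of $\Spec R_x$. Both sides of the first equality are reduced, so they agree.
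\end{proof}

\section{Multiplicity formulas}

We compute the cycle of $X_\eta$, compare different triangulations, and deduce the conjecture of \cite{BHS}.

\subsection{The cycle of a weight fibre}

We check the formula of Theorem \ref{intro3}(i) at good points.

Fix $\eta$ of weight $\mu$. For $\lambda\in O(\mu)$, identify $\Tcal^n_{\eta_\lambda}$ with $\Tcal^n_\eta$ by $\delta_\lambda\mapsto\delta$. Recall that $Z_{\eta_\lambda}$ is the reduced Zariski closure of the set of good points $(r,\delta)$ such that $\delta_\lambda$ is a parameter of $r$.

\begin{theo}\label{formula}
The $Z_{\eta_\lambda}$, for $\lambda\in O(\mu)$, are equidimensional of dimension $e$, and no two of them share a component. The completion of $Z_{\eta_\lambda}$ at a good point $x$ is $\Lambda_\lambda(x)$. Moreover
$$[X_\eta]=\sum_{\lambda\in O(\mu)}m(\mu,\lambda)\,C_{\eta_\lambda},\qquad\text{where }C_{\eta_\lambda}=\sum_{\lambda'\in O(\mu)}a(\lambda,\lambda')\,[Z_{\eta_{\lambda'}}].$$
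\end{theo}

\begin{proof}
The product matrix $ma$ is unitriangular. So by Corollary \ref{equidim} there are unique cycles $Z'_\lambda$ of dimension $e$ such that
$$[X_{\eta_\lambda}]=\sum_{\lambda'}(ma)(\lambda,\lambda')\,Z'_{\lambda'}\quad\text{for all }\lambda\in O(\mu).$$
By Theorem \ref{localmodel} and Proposition \ref{CCprop}, the completion of $Z'_\lambda$ at any good point $x$ is $[\Lambda_\lambda(x)]$. Every component involved contains a good point, by Corollary \ref{equidim}. So all the nonzero coefficients of $Z'_\lambda$ equal $1$, and no two of the $Z'_\lambda$ share a component.

It remains to identify the support of $Z'_\lambda$ with $Z_{\eta_\lambda}$. For a good point $x=(r,\delta)$, exactly one $\delta_\lambda$ is a parameter of $r$. For this $\lambda$ we have $s(x)\in\Lambda_\lambda$, so $x$ lies on $Z'_\lambda$. This gives one inclusion. It also shows that $\delta_\lambda$ is a parameter at every good point of $Z'_\lambda$ which lies on no other $Z'_{\lambda'}$. These points are dense in $Z'_\lambda$, which gives the other inclusion.
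\end{proof}

\subsection{Change of triangulation}

We determine the parameters of a general point of $Z_\eta$.

Let $Z$ be a component of $Z_\eta$. Call a good point $x\in Z$ \emph{general} if, for every rearrangement $j$,
$$j(x)\in Z_{j(\eta)}\ \Longrightarrow\ j(Z)\subset Z_{j(\eta)}.$$
General points are Zariski dense in $Z$. If $x=(r,\delta)$ is general and $j(\delta)$ is a parameter of $r$, then $j(Z)$ is a component of $Z_{j(\eta)}$ and $j(x)$ is general on it. It follows from Theorem \ref{formula} that $\delta$ itself is a parameter of $r$.

\begin{lem}\label{swap}
Let $x=(r,\delta)$ be a general point of $Z$, with triangulation $M_\bullet$. Suppose that $M_{i+1}/M_{i-1}$ splits, and let $M'_\bullet$ be the triangulation obtained by exchanging its two summands. Then $\mu_i-\mu_{i+1}\in\Z_{>0}^\Sigma$, and $M'_\bullet\cap D(r)$ has parameter $s_i*\delta$.
\end{lem}

\begin{proof}
Let $j(\delta)$ be the parameter of $M'_\bullet\cap D(r)$, and let $\mu'$ be its weight. Let $\widehat Z$ be a component of the completion of $Z$ at $x$. It is a component of $\Lambda_\mu(x)$. Since $j(Z)\subset Z_{j(\eta)}$, Theorem \ref{formula} at $j(x)$ shows that $M'_\bullet$ also deforms over $\widehat Z$. By uniqueness, the two deformed flags agree except in rank $i$. So the subquotient $M_{i+1}/M_{i-1}$ stays split over $\widehat Z$. As $\kappa=0$ on $\widehat Z$, the operator $\nu$ vanishes on this subquotient.

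Suppose that $\mu_{\tau,i}-\mu_{\tau,i+1}\in\Z_{\le0}$ for some $\tau$. The elementary matrix which sends $e_{\tau,i+1}$ to $e_{\tau,i}$ preserves $F^\mu$. So the corresponding entry of $\nu$ is nonzero on $\Lambda_\mu$, hence on $\widehat Z$. This is a contradiction.

Suppose that $\mu_{\tau,i}-\mu_{\tau,i+1}\notin\Z$ for some $\tau$. Let $\Bcal'\subset\Bcal$ be the stabilizer of both flags, so that $\Bcal/\Bcal'=E:=E(\delta_i/\delta_{i+1})$. The map $H^1(E)\to H^1(\Gcal_K,W(E))$ has a nonzero kernel, because its source has dimension $d$ and its target has smaller dimension. Since $H^2(\Bcal')=0$, a nonzero element of this kernel lifts to some $\xi\in H^1(\Bcal)$. The image of $\xi$ in $H^1(\Gcal_K,W(\Bcal))$ comes from $H^1(\Gcal_K,W(\Bcal'))$. We have $Q(\Bcal')=0$ by Lemma \ref{Qzero}, so we can change $\xi$ by an element of $H^1(\Bcal')$ to make this image zero.

Then $\xi$ comes from a tangent vector to the closed fibre of (\ref{smoothmodel}). Such a vector is tangent to every component of $\Lambda_\mu(x)$, in particular to $\widehat Z$. So both flags deform along it, and $\xi$ comes from $H^1(\Bcal')$. This contradicts the fact that $\xi$ has nonzero image in $H^1(E)$.

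Hence $\mu_i-\mu_{i+1}\in\Z_{>0}^\Sigma$. By symmetry the same holds for $\mu'$. Each $\mu'_\tau$ agrees with $\mu_\tau$ up to the order of the entries $i$ and $i+1$. So $\mu'=\mu$ and $j(\delta)=s_i*\delta$.
\end{proof}

\begin{theo}\label{invariance}
(i) At a general point $(r,\delta)$ of $Z_\eta$, every parameter $\delta'$ of $r$ satisfies $\delta'\approx\delta$.\\
(ii) Suppose that $\mu_i-\mu_{i+1}\in\Z_{>0}^\Sigma$. Away from the locus where $\delta_i\sim\eps^{\pm1}\delta_{i+1}$, the map $s_i*$ carries $Z_\eta$ onto $Z_{s_i*\eta}$, and $C_\eta$ to $C_{s_i*\eta}$. This locus is empty unless $s_i*\eta=\eta$.
\end{theo}

\begin{proof}
The triangulations of a multiplicity free object are the linear extensions of a partial order on its factors. So any two of them are linked by exchanges as in Lemma \ref{swap}. This proves (i).

For (ii), let $x=(r,\delta)$ be a general point of $Z_\eta$ with $\delta_i\not\sim\eps^{\pm1}\delta_{i+1}$. For each $\tau$, consider the $\tau$-part of $V(M_{i+1}/M_{i-1})$. It is a plane in which $\nu$ preserves the line defined by $M_i$ and the line defined by $F$. These lines are distinct, because $\mu_{\tau,i}>\mu_{\tau,i+1}$. So $\nu=0$ on this plane.

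Thus the class of $M_{i+1}/M_{i-1}$ lies in the kernel of $H^1(E)\to H^1(\Gcal_K,W(E))$, where $E=E(\delta_i/\delta_{i+1})$. By Lemma \ref{duality} this map is a surjection between spaces of dimension $d$. So the extension splits, and $s_i*x\in Z_{s_i*\eta}$ by Lemma \ref{swap}. By density and symmetry we get the assertion on $Z_\eta$.

By Proposition \ref{CCprop}, this applies to every $Z_{\eta_\lambda}$ with $a(\mu,\lambda)\ne0$. Since $s_i*(\delta_\lambda)=(s_i*\delta)_\lambda$, we get the assertion on $C_\eta$. Finally, if $\delta_i\sim\eps^{\pm1}\delta_{i+1}$, then $\eta_i/\eta_{i+1}$ is algebraic, and so $s_i*\eta=\eta$.
\end{proof}

Let $r\in\Xfrak(L)$ be arbitrary, and let $C$ be a cycle on $\Xfrak\times\Tcal^n_\eta$ whose support consists of admissible points. The support has finitely many points over $r$, and its completions at these points are finite over $\widehat\Ocal_{\Xfrak,r}$. Let $(C)_r$ be the sum of the push-forwards to $\Spec\widehat\Ocal_{\Xfrak,r}$ of the completions of $C$.

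\begin{cor}\label{everyr}
For every $r$ and $\eta$ we have $([X_\eta])_r=\sum_\lambda m(\mu,\lambda)\,(C_{\eta_\lambda})_r$. The cycle $(C_\eta)_r$ is effective of dimension $e$, and depends only on $r$ and on the class of $\eta$ for $\approx$.
\end{cor}

\begin{proof}
This follows from Theorems \ref{formula} and \ref{invariance}(ii). A move with $s_i*\eta=\eta$ requires no proof, and for any other move the excluded locus is empty.
\end{proof}

\subsection{The locally analytic Breuil--M\'ezard conjecture}

We recall the constituents of principal series and prove Theorem \ref{intro1}.

We use the functors $\Fcal_{\overline P}$ of Orlik and Strauch \cite{OS1}, \cite{OS2}, in the generality of \cite[\S2 and Appendix]{AH}. Let $\delta$ have weight $\mu$. Then $I_\delta$ is the image under $\Fcal_{\overline B}$ of the Verma module induced from the inverse of $\delta_1\otimes\cdots\otimes\delta_n\eps^{n-1}$. Let $\Pi(\delta)\subset I_\delta$ be the image of its simple quotient. By exactness we have, in the Grothendieck group:
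\begin{equation}\label{JH}
[I_\delta]=\sum_{\lambda\in O(\mu)}m(\mu,\lambda)\,[\Pi(\delta_\lambda)].
\end{equation}

Let $\overline P\supset\overline B$ be the parabolic subgroup whose Levi factor has as simple roots the $i$ with $\mu_i-\mu_{i+1}\in\Z_{>0}^\Sigma$. Let $\overline N$ be its unipotent radical. Then $\Pi(\delta)=\Fcal_{\overline P}(\LL,\pi)$, where $\LL$ is a simple module for which $\overline P$ is maximal, and $\pi$ is a smooth principal series of the Levi factor. We need two facts about $\Fcal_{\overline P}(\LL,\pi')$ for $\pi'$ smooth and irreducible. It is topologically irreducible. And its Hausdorff $\overline N$-coinvariants are $(\LL^{\overline N})^\vee\otimes\pi'$. The second fact is due to Orlik and Schraen \cite{OSc}; see \cite{Br} and \cite[\S2]{AH}.

\begin{lem}\label{OS}
Let $\delta$ be generic.\\
(i) The representation $\Pi(\delta)$ is absolutely irreducible.\\
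(ii) It embeds in $I_{\delta'}$ if and only if $\delta'\approx\delta$.\\
(iii) If it is a constituent of $I_{\delta'}$, then $\delta'$ is generic.
\end{lem}

\begin{proof}
The smooth principal series $\pi$ is absolutely irreducible by \cite[Th.~4.2]{BZ}, which gives (i). By Frobenius reciprocity and the formula for coinvariants, the $\delta'$ in (ii) have weight $\mu$ and correspond to the characters in the Jacquet module of $\pi$. These form one orbit under the Weyl group of the Levi factor, whose simple reflections act by (\ref{star}). This gives (ii).

An irreducible constituent of a smooth principal series embeds in a principal series induced from a Weyl conjugate character. So, by (\ref{JH}), every irreducible constituent of $I_{\delta'}$ embeds in $I_{\delta''}$ for a rearrangement $\delta''$ of $\delta'$. Rearrangements preserve genericity, so (iii) follows from (ii).
\end{proof}

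\begin{theo}\label{BM}
Let $r\in\Xfrak(L)$ be trianguline and generic. There is a unique family of effective cycles $C_{r,\Pi}$ of dimension $e-n$ on $\Spec\widehat\Ocal_{\Xfrak,r}$ such that, for all $\delta\in\Tcal^n(L)$:
$$[\Spec\widehat\Ocal_{X_\delta,(r,\delta)}]=\sum_\Pi m_{\delta,\Pi}\,C_{r,\Pi}.$$
The left side is $0$ if $(r,\delta)\notin X$.
\end{theo}

\begin{proof}
Let $\delta$ have restriction $\eta$ and weight $\mu$. Let $Z_r(\delta)\subset\Spec\widehat\Ocal_{\Xfrak,r}$ be the completion at $r$ of the fibre of $Z_\eta$ over $\delta$. Set
$$C_r(\delta):=\sum_{\lambda\in O(\mu)}a(\mu,\lambda)\,[Z_r(\delta_\lambda)].$$
We first show that these cycles have dimension $e-n$ and that
\begin{equation}\label{deltafibre}
[\Spec\widehat\Ocal_{X_\delta,(r,\delta)}]=\sum_{\lambda\in O(\mu)}m(\mu,\lambda)\,C_r(\delta_\lambda).
\end{equation}
All terms vanish unless $x=(r,\delta)$ is admissible. Assume that it is. Then $x$ is good, and we use the notation of \S\ref{model}.

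Since $r$ is generic, $\Ncal$ has no factor $E(\eps)$, so $Q(\Ncal)=0$. By (\ref{togr}), any unramified first order deformation of $\delta$ lifts to $H^1(\Bcal)$. The image of the lift in $H^1(\Gcal_K,W(\Bcal))$ comes from $H^1(\Gcal_K,W(\Ncal))$. So we can make this image zero by adding an element of $H^1(\Ncal)$. It follows that
$$\Spf R_x\longrightarrow[S/B]^\wedge_{s(x)}\times(\mathbb G_m^n)^\wedge$$
is formally smooth, where the second coordinate is the value of $\delta_A$ at a uniformizer. Its fibre over the closed point of the second factor is therefore still formally smooth over $[S/B]^\wedge_{s(x)}$, of relative dimension $e+dn-n$. By Theorems \ref{localmodel} and \ref{formula}, the preimages of $\overline S_\mu$ and $\Lambda_\lambda$ in this fibre are $\Spec\widehat\Ocal_{X_\delta,x}$ and $Z_r(\delta_\lambda)$. So they have dimension $e-n$, and (\ref{deltafibre}) follows from Proposition \ref{CCprop}.

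Next, let $\delta\approx\delta'$ be generic. Theorem \ref{invariance}(ii), applied to each $Z_{\eta_\lambda}$ with $a(\mu,\lambda)\neq0$, gives $C_r(\delta)=C_r(\delta')$. By Lemma \ref{OS}(i) and (ii) we can therefore define
$$C_{r,\Pi}:=\begin{cases}C_r(\delta)&\text{if }\Pi\simeq\Pi(\delta)\text{ with }\delta\text{ generic,}\\0&\text{otherwise.}\end{cases}$$
For generic $\delta$, the required formula follows from (\ref{JH}) and (\ref{deltafibre}). For other $\delta$, the left side is $0$ because $r$ is generic, and the right side is $0$ by Lemma \ref{OS}(iii).

Finally we prove uniqueness. The matrix $m$ is invertible, so the formulas for generic $\delta$ determine the $C_{r,\Pi(\delta)}$. For the other $\delta$, the formulas and effectivity force the remaining cycles to vanish.
\end{proof}

\begin{rem}\label{wording}
{\rm (i) The word ``effective'' does not appear in \cite[Conj.~4.3.4]{BHS}. It is needed only for uniqueness, and only for the constituents of non-generic principal series. The formulas alone cannot separate, for instance, the trivial and the Steinberg representations of $\GL_2(K)$.\\
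(ii) The cycles $C_{r,\Pi}$ have codimension $dn(n+1)/2+n$. The value $dn(n+3)/2$ printed in \cite[Conj.~4.3.4]{BHS} agrees with this when $K=\Qp$, and should be replaced by it in general, since $\Tcal^n_\eta$ has dimension $n$.\\
(iii) The proof also shows which cycles vanish. For generic $\delta$ of weight $\mu$, we have $C_{r,\Pi(\delta)}\ne0$ if and only if $x=(r,\delta)$ is admissible and $s(x)\in\Lambda_\lambda$ for some $\lambda$ with $a(\mu,\lambda)\ne0$.}
\end{rem}

\end{document}
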